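\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\HH}{\mathbb H}
\newcommand{\cN}{\mathcal N}
\newcommand{\cF}{\mathcal F}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cS}{\mathcal S}
\newcommand{\cR}{\mathcal R}
\newcommand{\cI}{\mathcal I}
\newcommand{\cE}{\mathcal E}
\newcommand{\cA}{\mathcal A}
\newcommand{\pr}{\operatorname{pr}}

\begin{document}
\title{Best Lipschitz maps and stretch loci for linear representations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Best Lipschitz maps between hyperbolic surfaces attain their Lipschitz constant along a canonical geodesic lamination. Daskalopoulos and Uhlenbeck asked what takes the place of this lamination for $SL(n,\R)$, and for small Lipschitz constants. We study this question for an arbitrary reductive representation in $GL(n,\R)$ of the fundamental group of a closed hyperbolic manifold, taking as target the space of norms on $\R^n$, the injective hull of the symmetric space. The best Lipschitz constant $L$ is then the largest ratio of lengths, and the canonical stretch locus is a union of complete geodesics. The main result is that this locus has Hausdorff dimension one unless $2L$ is one of the integers $1,\dots,n-1$. Each of these values is a true exception. No discreteness, Anosov or genericity assumption is made. For $SL(3,\R)$ and $L>1$ we show moreover that the locus is an immersed geodesic lamination.
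\end{abstract}
\maketitle

\section{Introduction}

Thurston's theory of minimal stretch maps \cite{thurston} attaches a number and a set to a pair of marked hyperbolic surfaces. The number is the smallest Lipschitz constant in the homotopy class, and it equals the supremum of the ratios of lengths of closed geodesics. The set is the locus where every best Lipschitz map attains this constant. Unless the two surfaces coincide, it is a geodesic lamination and therefore has Hausdorff dimension one (cf. \cite{BS}). Gu\'eritaud and Kassel \cite{GK} obtained the length formula and the lamination for equivariant maps between hyperbolic spaces with Lipschitz constant larger than one. Daskalopoulos and Uhlenbeck \cite{DU} approached the theory through Schatten $p$-harmonic maps and proved that the limiting dual measures are supported on the lamination. They point out that much of their analysis makes sense for smaller Lipschitz constants and for the target $SL(n,\R)/SO(n)$, and that in both cases a substitute for the lamination is missing.

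This paper has two goals. The first is to pose Thurston's problem for an arbitrary linear representation in such a way that the number and the set keep their meaning. This part is elementary. The second is to prove that the set is as thin as a lamination. The curvature comparison which does this in rank one is not available, and we replace it by an argument combining entropy with algebraic geometry.

Throughout, $M=\HH/\Gamma$ is a closed hyperbolic manifold of dimension $m\ge2$, $V=\R^n$, and $\rho:\Gamma\to GL(V)$ is a reductive representation (a direct sum of irreducible ones) with unbounded image. Let $\cN$ be the space of norms on $V$, with the invariant distance
\[
d(\nu,\nu')=\sup_{v\ne0}\Big|\log\frac{\nu(v)}{\nu'(v)}\Big|.
\]
The Euclidean norms form the symmetric space $GL(n,\R)/O(n)$ with a Finsler metric. The space $\cN$ is its injective hull (cf. \cite{haettel}) and lies within bounded distance of it. Let $L$ be the infimum of the Lipschitz constants of $\rho$-equivariant maps $f:\HH\to\cN$, and call $f$ \emph{best Lipschitz} if it attains $L$. Let $\lambda_f\subset M$ be the set where the local Lipschitz constant of such a map equals $L$. Set
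\[
\lambda=\bigcap_{f\ \text{best Lipschitz}}\lambda_f,\qquad
K=\sup_{\gamma\ne1}\frac{\log r(\rho(\gamma))}{\ell(\gamma)},
\]
where $r$ is the spectral radius and $\ell$ the translation length in $\HH$. We call $\lambda$ the \emph{canonical stretch locus}. A \emph{leaf} is a complete geodesic along which every best Lipschitz map multiplies distances by $L$.

For $n=1$ we have $\cN=\R$, and this is the setting of \cite{DU1}. For a Fuchsian representation of a surface group in $SL(2,\R)$, the number $2K$ is Thurston's constant. The enlargement of the target cannot be avoided if we want $L=K$: for $SL(2,\R)$ and $2K<1$, the best Lipschitz constant of maps into the hyperbolic plane can exceed the ratio of lengths (cf. \cite[Section 10]{GK}).

Section~\ref{sec:norms} contains the construction of best Lipschitz maps and the proof of the following.

\begin{theorem}\label{thm:KL}
\leavevmode
\begin{itemize}
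\item[$(i)$] Best Lipschitz maps exist, and $L=K>0$.
\item[$(ii)$] The set $\lambda$ is compact, non-empty, and equal to the union of the leaves.
\item[$(iii)$] There is a best Lipschitz map $f$ with $\lambda_f=\lambda$.
\end{itemize}
\end{theorem}

The next theorem is the main result of the paper.

\begin{theorem}\label{thm:main}
Assume that $2L\notin\{1,2,\dots,n-1\}$. Then:
\begin{itemize}
\item[$(i)$] The canonical stretch locus $\lambda$ has Hausdorff dimension one.
\item[$(ii)$] The geodesic flow along its leaves has zero topological entropy.
\item[$(iii)$] Let $f$ be any continuous equivariant map from $\HH$ to $GL(n,\R)/O(n)$, or to $\cN$. The union of the complete geodesics along which $d(f(p),f(q))-L\,d(p,q)$ is bounded below has Hausdorff dimension one.
\end{itemize}
\end{theorem}

The list of exceptions cannot be shortened. If $M$ is an oriented surface and $\rho$ is the sum of the $a$-th symmetric power of its holonomy in $SL(2,\R)$ and a trivial representation, then $2L=a$ and $\lambda=M$. For $n=2$ the only exception is the critical Lipschitz constant of \cite{GK}, and the theorem covers the range below it as well as the range above. For Hitchin representations we obtain the same alternative as in Teichm\"uller space.

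\begin{corollary}\label{cor:hitchin}
Let $M$ be an oriented surface and $\rho:\Gamma\to SL(n,\R)$ a Hitchin representation. Either $\rho$ is the Fuchsian representation determined by $M$, or $2L>n-1$ and $\lambda$ has Hausdorff dimension one.
\end{corollary}

The proof of Theorem~\ref{thm:main} takes up Sections~\ref{sec:measure}--\ref{sec:dim}. If the stretch locus is too large, then $\Gamma$ carries a stationary random geodesic of positive entropy which is maximally stretched. In Section~\ref{sec:measure} we attach to it Oseledets subspaces, and show that they satisfy an inequality of cross ratios. In Section~\ref{sec:past} we fix the past of the geodesic and take the Zariski closure of all possible forward subspaces. The key point is that this variety, although defined by the past, is also determined by the future. The same principle turns the inequality into an identity on a product of two varieties. In Section~\ref{sec:dim} we restrict the identity to a curve and find a real analytic kernel of rank at most $n$ whose size is $|s-t|^{2L}$. This is possible only if $2L$ is an integer smaller than $n$.

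Leaves can cross (cf. Remark~\ref{rem:cross}), so $\lambda$ need not be a lamination. In Section~\ref{sec:cross} we give a condition under which it is an immersed one.

\begin{theorem}\label{thm:cross}
Let $n\ge2$, let $L_2$ be the best Lipschitz constant of $\Lambda^2\rho$, and assume $2L-L_2>1$. Then there are $\theta_0>0$ and a compact flow-invariant set $\cI^+\subset T^1M$, projecting onto $\lambda$, such that distinct vectors of $\cI^+$ at the same point make an angle of at least $\theta_0$. The assumption holds for representations in $SL(2,\R)$ with $L>1/2$ and in $SL(3,\R)$ with $L>1$.
\end{theorem}

In particular the theorem applies to every convex projective structure on a surface $M$ other than the hyperbolic structure of $M$ itself. The inequality is sharp, since $2L-L_2=1$ for the symmetric powers above.

We now describe the closest earlier work. Canary and Kim \cite{CK} deduce from \cite{GK} that, for two Fuchsian representations of a closed surface group, the almost maximally stretched closed geodesics grow subexponentially. They also show that positive entropy can occur when the ratio of lengths is one. Zero entropy of maximizing measures was proved by Bochi and Rams \cite{BR} for dominated $2\times2$ cocycles with a non-overlapping condition, and by Gao and Shen \cite{GS} for analytic potentials over analytic expanding circle maps. Dai and Knieper \cite{DK} give maximally stretched measures of positive entropy in variable negative curvature. Ratios of lengths of Anosov representations are studied in \cite{CDPW}, and extremal laminations for products of Fuchsian representations in \cite{DGK}.

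Several of our tools are borrowed. Best Lipschitz maps into $\cN$ are a version of the extremal norms used for the joint spectral radius, and the semigroup of Section~\ref{sec:measure} is modeled on the limit semigroup of that theory (cf. \cite{wirth}, \cite{BG}). The regularization in Section~\ref{sec:norms} comes from weak KAM theory (cf. \cite{bernard}), and Theorem~\ref{thm:cross} is in the spirit of Mather's graph theorem \cite{mather}. Lemma~\ref{lem:dimzero} is a simple relative of the entropy formulas of \cite{LY}. Zariski closures of conditional measures are a familiar tool in measure rigidity (cf. \cite{EK}).

Three problems are left open. We do not describe $\lambda$ at the exceptional values of $L$. We do not describe the stretch locus of best Lipschitz maps with values in the symmetric space itself when their constant exceeds $K$. Finally, we do not know whether $\lambda$ consists of closed geodesics for almost every $\rho$, as it does in Thurston's case.

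\section{Best Lipschitz maps into the space of norms}\label{sec:norms}

In this section we prove Theorem~\ref{thm:KL}. Everything rests on the fact that the Lipschitz condition is linear in the norm.

\subsection{Preliminaries}
We view $\HH$ as the hyperboloid in $\R^{m,1}$, with inner product $(\,,)^\sharp$ and base point $o=(0,\dots,0,1)$, so that $\Gamma\subset O(m,1)$. We use the standard Euclidean norms on $\R^{m,1}$ and $V$, and write $\|\cdot\|$ for operator norms. Then
\[
\|\gamma\|=\|\gamma^{-1}\|=e^{d(o,\gamma o)}.
\]
The letters $C$ and $c$, when used as constants, are positive and may change from line to line.

Write $f_p$ for the norm $f(p)$. Equivariance means $f_{\gamma p}(\rho(\gamma)v)=f_p(v)$, and $f$ is $L$-Lipschitz if and only if
\begin{equation}\label{eq:lip}
f_q(v)\le e^{Ld(p,q)}f_p(v)\quad\text{for all } p,q\in\HH,\ v\in V.
\end{equation}
Thus a convergent positive linear combination of best Lipschitz maps is best Lipschitz. The dual norms $f^*_p$ on $V^*$ satisfy
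\begin{equation}\label{eq:dual}
\sup_v\frac{f_q(v)}{f_p(v)}=\sup_w\frac{f^*_p(w)}{f^*_q(w)},
\end{equation}
so $f^*$ has the same Lipschitz constant as $f$.

\subsection{Existence of best Lipschitz maps}

\begin{lemma}\label{lem:growth}
There is $C$ such that $\|\rho(\gamma)\|\le C\|\gamma\|^K$ for all $\gamma\in\Gamma$.
\end{lemma}
\begin{proof}
Since $r(A)r(A^{-1})\ge1$, we have $K\ge0$. The linear span of $\rho(\Gamma)$ is a semisimple algebra, so the form $Tr(AB)$ is non-degenerate on it. Choose $\eta_1,\dots,\eta_N\in\Gamma$ whose images span. Then
\[
\|\rho(\gamma)\|\le C\max_i|Tr\,\rho(\eta_i\gamma)|\le Cn\max_ie^{K\ell(\eta_i\gamma)}\le C\|\gamma\|^K.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:KL}$(i)$]
If $f$ is equivariant and $p$ lies on the axis of $\gamma$, then
\begin{equation}\label{eq:axis}
\log r(\rho(\gamma))\le d(f_p,f_{\gamma p})\le \operatorname{Lip}(f)\,\ell(\gamma).
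\end{equation}
Hence $K\le L$. Also $K$ is finite, because $\log\|\rho(\gamma)\|\le Cd(o,\gamma o)$ and every conjugacy class contains an element with $d(o,\gamma o)\le C\ell(\gamma)$. By Lemma~\ref{lem:growth},
\[
f_p(v)=\sup_{\gamma\in\Gamma}e^{-Kd(p,\gamma o)}|\rho(\gamma)^{-1}v|
\]
is finite. It defines an equivariant $K$-Lipschitz map, so $L=K$. Unboundedness of $\rho$ is needed only for $K>0$, which follows from the lemma.
\end{proof}

\subsection{The canonical stretch locus}
Let $f$ be equivariant and $L$-Lipschitz. Call a unit vector $e$ at $p$ \emph{steep} for $f$ if there are $p_i\ne q_i$ tending to $p$, with the direction from $p_i$ to $q_i$ tending to $e$, and unit vectors $v_i$ such that
\begin{equation}\label{eq:steep}
\log f_{q_i}(v_i)-\log f_{p_i}(v_i)\ge(L-o(1))\,d(p_i,q_i).
\end{equation}
A point lies in $\lambda_f$ exactly when it carries a steep vector. By (\ref{eq:dual}), $e$ is steep for $f$ if and only if $-e$ is steep for $f^*$.

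\begin{lemma}\label{lem:reg}
There is an equivariant $L$-Lipschitz map $Rf$ with the following property. If $e$ is steep for $Rf$ and $c(t)=\exp(te)$, then for some $v\ne0$
\[
f_{c(t)}(v)=e^{Lt}f_{c(0)}(v)\quad\text{for all }t\ge0.
\]
\end{lemma}
\begin{proof}
For $t>0$ define the norms
\[
f^t_p(v)=\max_{q\in\HH}f_q(v)\,e^{-Ld(p,q)^2/2t}.
\]
They satisfy $f\le f^t\le e^{Lt/2}f$. A maximizing point $q$ has $d(p,q)\le t$, since otherwise moving $q$ toward $p$ would increase the value. Using $q$ as a competitor at nearby points, we see that $f^t$ is $L$-Lipschitz. Let $Rf=\sum\epsilon_tf^t$, summed over positive rational $t$, where $\epsilon_t>0$ and $\sum\epsilon_te^{Lt/2}<\infty$.

Assume (\ref{eq:steep}) holds for $Rf$, with $v_i\to v$, and let $\delta_i=d(p_i,q_i)$. The numbers $e^{L\delta_i}f^t_{p_i}(v_i)-f^t_{q_i}(v_i)$ are non-negative and their weighted sum is $o(\delta_i)$. So (\ref{eq:steep}) holds for each $f^t$. Let $q_i'$ be a maximizing point for $f^t_{q_i}(v_i)$, and pass to a subsequence with $q_i'\to q$. Then
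\[
(L-o(1))\delta_i\le\frac L{2t}\big(d(p_i,q_i')^2-d(q_i,q_i')^2\big).
\]
Dividing by $\delta_i$ gives $\langle\exp_p^{-1}q,e\rangle\ge t$. Since $d(p,q)\le t$, we get $q=c(t)$. Thus $c(t)$ is a maximizing point for $f^t_p(v)$. In terms of the Lipschitz function $u(t)=\log f_{c(t)}(v)$, this gives
\[
u(t)-u(s)\ge L\,\frac{t^2-s^2}{2t}
\]
for $0\le s<t$, first for rational $t$ and then for all $t$. Hence $u'=L$ almost everywhere.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:KL}$(ii)$ and $(iii)$]
For a best Lipschitz map $f$, let $\cI_f\subset T^1M$ be the closed set of vectors tangent to complete geodesics along which $f$ multiplies distances by $L$. The set of vectors tangent to leaves is $\cI=\bigcap_f\cI_f$. By the Lindel\"of property, countably many maps suffice in this intersection. Equality in (\ref{eq:lip}) for a sum forces equality for each term. So a positive combination $f$ of these maps has $\cI_f=\cI$.

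Set $f'=Rf$ and $f''=(R(f'^*))^*$. Let $e$ be steep for $f''$, and let $c(t)=\exp(te)$. Then $-e$ is steep for $R(f'^*)$. By Lemma~\ref{lem:reg} and (\ref{eq:dual}), for each $t>0$ there is $v\neq 0$ with $f'_{c(0)}(v)=e^{Lt}f'_{c(-t)}(v)$. By (\ref{eq:lip}), $\log f'_{c(s)}(v)$ is then affine of slope $L$ for $-t\le s\le 0$, so $\dot c(-t)$ is steep for $f'$. Applying the lemma again, $f$ multiplies distances by $L$ on $c([-t,\infty))$. As $t$ is arbitrary, $e\in\cI$.

If $\pi:T^1M\to M$ is the projection, we have shown
\[
\pi(\cI)\subset\lambda\subset\lambda_{f''}\subset\pi(\cI).
\]
Finally $\lambda_{f''}$ is compact and non-empty, because the local Lipschitz constant is upper semicontinuous and has supremum $L$.
\end{proof}

\begin{remark}\label{rem:cross}
By (\ref{eq:axis}), a closed geodesic with $\log r(\rho(\gamma))=L\ell(\gamma)$ is a leaf. This gives $\lambda=M$ for the symmetric powers in the introduction. It also shows that leaves can cross. Take two crossing simple closed geodesics on a surface $M$, complete each to a maximal lamination, and stretch along these laminations by the same factor as in \cite{thurston}. Both geodesics are leaves for the direct sum of the two resulting representations in $SL(2,\R)$.
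\end{remark}

\section{Maximally stretched measures}\label{sec:measure}

For $b>0$ let
\[
\cE_b=\{\gamma\in\Gamma:\|\rho(\gamma)\|\ge b^{-1}\|\gamma\|^L\}.
\]
These are the elements for which Lemma~\ref{lem:growth} is sharp up to a constant. Theorem~\ref{thm:main} will follow quickly from the next statement.

\begin{theorem}\label{thm:integer}
Suppose that, for some $b$, the number of elements of $\cE_b$ of word length at most $l$ has positive upper exponential growth rate in $l$. Then $2L\in\{1,\dots,n-1\}$.
\end{theorem}

\emph{We assume the hypothesis of this theorem until the end of Section~\ref{sec:int}.} In the present section we turn it into a statement about invariant measures.

\subsection{The shift}
Fix an ordered finite symmetric generating set $\Sigma$ of $\Gamma$. The \emph{normal form} of $\gamma$ is the lexicographically first of the shortest words representing it. Subwords of normal forms are normal forms. The images of $o$ under the prefixes of a normal form lie on a uniform quasi-geodesic. By the Morse lemma,
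\[
\|\gamma_1\gamma_2\gamma_3\|\ge c\,\|\gamma_1\|\,\|\gamma_2\|\,\|\gamma_3\|
\]
whenever $\gamma_1\gamma_2\gamma_3$ is a subdivision of a normal form. Together with Lemma~\ref{lem:growth}, this gives $b'$ such that every subword of the normal form of an element of $\cE_b$ represents an element of $\cE_{b'}$.

Let $\mathcal L$ be the set of all these subwords. Let $\Omega\subset\Sigma^{\mathbb Z}$ consist of the sequences whose finite subwords all lie in $\mathcal L$, and let $\sigma$ be the shift. Imposing this condition only on subwords of length $l$ defines a subshift of finite type, whose entropy is at least the growth rate of $\mathcal L$. These subshifts decrease to $\Omega$, so $\Omega$ has positive topological entropy. We fix an ergodic probability measure $\mu$ on $\Omega$ of entropy $h>0$.

The \emph{past} of $\omega\in\Omega$ is $(\omega_i)_{i<0}$ and its \emph{future} is $(\omega_i)_{i\ge0}$. They generate $\sigma$-algebras $\cF^-$ and $\cF^+$. Statements about random variables are understood up to null sets. For $l>0$ put
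\[
g_l(\omega)=\omega_0\cdots\omega_{l-1},\qquad g_{-l}(\omega)=(\omega_{-l}\cdots\omega_{-1})^{-1}.
\]
A measurable map $Z$ from $\Omega$ to a $\Gamma$-space is \emph{equivariant} if $Z(\omega)=\omega_0Z(\sigma\omega)$. In that case $Z(\omega)=g_lZ(\sigma^l\omega)$ for all $l\in\mathbb Z$. The arguments below are symmetric under the reversal $\omega_i\mapsto\omega_{-1-i}^{-1}$, which exchanges past and future.

\subsection{The Oseledets splitting}
Let $\mathbb S$ be the sphere at infinity of $\HH$, viewed as the set of null lines. The points $g_{\pm l}o$ converge exponentially fast to distinct points $z^\pm(\omega)\in\mathbb S$. The top Lyapunov exponent $\chi_0$ of $g_l$ on $\R^{m,1}$ is positive and simple. Since $g_l\in\cE_{b'}$, the top exponent of $\rho(g_l)$ is $L\chi_0$. Let $k$ be its multiplicity.

We use the multiplicative ergodic theorem in the following form (cf. \cite{ruelle}). There is an equivariant splitting $V=E(\omega)\oplus E'(\omega)$ with $\dim E=k$. The space $E$ depends only on the future and $E'$ only on the past. The map $\rho(g_l)$ sends $E(\sigma^l\omega)$ onto $E(\omega)$ with all singular values $e^{lL\chi_0+o(l)}$, and its norm on $E'(\sigma^l\omega)$ has a strictly smaller exponential rate. The span of the $k$ longest axes of the image under $\rho(g_l)$ of the unit ball converges to $E(\omega)$ exponentially, at a rate independent of $\omega$. The corresponding splitting of $\R^{m,1}$ is $z^+\oplus(z^-)^\perp$.

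Let $F\subset V^*$ be the annihilator of $E'$, and set
\[
x(\omega)=(z^+,E)\in\mathcal X=\mathbb S\times Gr_k(V),\qquad
y(\omega)=(z^-,F)\in\mathcal Y=\mathbb S\times Gr_k(V^*).
\]
Then $x$ is $\cF^+$-measurable, $y$ is $\cF^-$-measurable, and both are equivariant. By the exponential convergence there is $\kappa>0$ such that $\Omega$ is a countable union of measurable sets, on each of which
\begin{equation}\label{eq:holder}
d(x(\omega),x(\omega'))\le Ce^{-\kappa l}\quad\text{whenever }\omega_i=\omega'_i\text{ for }0\le i<l.
\end{equation}
The same holds for $y$ and the past.

A point $x\in\mathcal X$ has homogeneous coordinates $v=(v_1,v_2)$ in $\mathbf V=\R^{m,1}\oplus\Lambda^kV$. Identifying $\R^{m,1}$ with its dual by $(\,,)^\sharp$, a point $y\in\mathcal Y$ has homogeneous coordinates $w=(w_1,w_2)\in\mathbf V^*$. Put $\Delta_j(x,y)=\langle w_j,v_j\rangle$, and call $(x,y)$ \emph{transverse} if $\Delta_1\Delta_2\ne0$. For a transverse pair define, using unit representatives,
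\[
\Phi(x,y)=a_1\log|\Delta_1(x,y)|+a_2\log|\Delta_2(x,y)|,\qquad a_1=-L,\quad a_2=1/k.
\]
These definitions extend to the complexifications $\mathcal X_\C$ and $\mathcal Y_\C$.

\subsection{The limiting projections}
Let $\cS\subset End(V)\times End(\R^{m,1})$ be the closure of
\[
\{(|t|^L\rho(\gamma),\,t\gamma):t\in\R\setminus\{0\},\ \gamma\in\Gamma\}.
\]
It is a semigroup, invariant under $(A,B)\mapsto(|t|^LA,tB)$. By Lemma~\ref{lem:growth}, applied also to powers, each $(A,B)\in\cS$ satisfies
\begin{equation}\label{eq:semi}
\|A\|\le C\|B\|^L,\qquad r(A)\le r(B)^L.
\end{equation}

For a transverse pair $x=(z^+,E)$, $y=(z^-,F)$, let $P_{x,y}$ be the projection onto $z^+$ along $(z^-)^\perp$. Let $\Pi_{x,y}$ be the projection onto $E$ along the annihilator of $F$. For two transverse pairs,
\begin{equation}\label{eq:cross}
\begin{split}
Tr(P_{x,y}P_{x',y'})&=\frac{\Delta_1(x',y)\Delta_1(x,y')}{\Delta_1(x,y)\Delta_1(x',y')},\\
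\det(\Pi_{x,y}\Pi_{x',y'}|_E)&=\frac{\Delta_2(x',y)\Delta_2(x,y')}{\Delta_2(x,y)\Delta_2(x',y')}.
\end{split}
\end{equation}
Let $\cR$ be the set of real transverse pairs with $(\Pi_{x,y},P_{x,y})\in\cS$.

\begin{proposition}\label{prop:proj}
For almost every $\omega$, the pair $(x(\omega),y(\omega))$ lies in $\cR$.
\end{proposition}
\begin{proof}
Let $e^{\phi_0}$ be the factor by which $\omega_0$ stretches the line $z^+(\sigma\omega)$. Let $e^{\phi_1}$ be the Jacobian of $\rho(\omega_0):E(\sigma\omega)\to E(\omega)$. The bounded function $\phi=\phi_1-kL\phi_0$ has mean zero. Atkinson's theorem \cite{atkinson} states that, for any measurable set and any $\epsilon>0$, almost every point of the set returns to it at infinitely many times $l$ for which the Birkhoff sum $\phi^{(l)}$ satisfies $|\phi^{(l)}|<\epsilon$. Apply this to the preimages of a countable base of $\mathcal X\times\mathcal Y$. For almost every $\omega$ we get a sequence $l\to\infty$ along which
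\[
(x,y)(\sigma^l\omega)\to(x,y)(\omega),\qquad\phi^{(l)}(\omega)\to0.
\]
Let $P$ and $\Pi$ be the projections at $\omega$, and let $t_l=\exp(-\phi_0^{(l)}(\omega))$. Then $t_lg_l\to P$. By (\ref{eq:semi}) the maps $t_l^L\rho(g_l)$ are bounded, and we may assume that they converge to some $A$. They tend to zero on $E'(\sigma^l\omega)$, and they send $E(\sigma^l\omega)$ to $E(\omega)$ with Jacobian $e^{\phi^{(l)}}\to1$. Therefore
\[
(A,P)\in\cS,\qquad A=\Pi A\Pi,\qquad|\det(A|_E)|=1.
\]
All $(A^j,P)$ lie in $\cS$, so the powers of $A|_E$ are bounded. They are relatively compact in $GL(E)$, and hence a sequence of them tends to the identity. Thus $(\Pi,P)\in\cS$.
\end{proof}

\begin{corollary}\label{cor:mono}
If $(x,y),(x',y')\in\cR$, and $(x,y')$, $(x',y)$ are transverse, then
\[
\Phi(x,y')+\Phi(x',y)\le \Phi(x,y)+\Phi(x',y').
\]
\end{corollary}
\begin{proof}
Let $(A,B)\in\cS$ be the product of the two pairs of projections. Since $B$ has rank one, (\ref{eq:semi}) gives $|\det(A|_E)|^{1/k}\le r(A)\le|Tr\,B|^L$. Now use (\ref{eq:cross}).
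\end{proof}

\section{The past and the future}\label{sec:past}

This section is the heart of the proof. We show that certain algebraic objects which are defined by the past are also determined by the future. The reason is that the past carries only $o(l)$ information about the next $l$ letters.

\subsection{Two entropy estimates}
We write $H$ for entropy and $I$ for mutual information. In this subsection $Z$ is an equivariant map into a Grassmannian of a finite-dimensional real representation of $\Gamma$. Embed the Grassmannian in a Euclidean space, and let $[Z]_s$ be the cube containing $Z$ in the grid of side $e^{-s}$. It takes at most $e^{Cs}$ values for $s\ge1$.

\begin{lemma}\label{lem:dimzero}
If $H([Z]_s\,|\,\cF^+)=o(s)$ as $s\to\infty$, then $Z$ is $\cF^+$-measurable.
\end{lemma}
\begin{proof}
Let $\cF_j$ be generated by the $\omega_i$ with $i\ge-j$, and let
\[
Z_j=Z\circ\sigma^{-j}=\omega_{-j}\cdots\omega_{-1}Z.
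\]
Given $\cF_j$, each of $Z$ and $Z_j$ determines the other.

Suppose first that $I(\omega_{-1};Z\,|\,\cF^+)=0$. By stationarity $I(\omega_{-j-1};Z\,|\,\cF_j)=0$ for all $j\ge0$. By the chain rule, $Z$ is conditionally independent of the past given the future. As $Z$ is a function of $\omega$, it is $\cF^+$-measurable.

Otherwise there is a finite partition $\mathcal B$ of the Grassmannian, whose boundaries are null for the law of $Z$, such that
\[
\theta=I(\omega_{-1};\mathcal B(Z)\,|\,\cF^+)>0.
\]
Let $e^a$ bound the Lipschitz constants of the generators on the Grassmannian, and put $s=(a+1)l$. For $0\le j<l$, the cube $[Z]_s$ and $\cF_j$ determine $Z_j$ up to an error $Ce^{-l}$. They therefore determine $\mathcal B(Z_j)$ outside an event whose probability tends to zero as $l\to\infty$, uniformly in $j$. By Fano's inequality,
\[
I(\omega_{-j-1};[Z]_s\,|\,\cF_j)\ge I(\omega_{-j-1};\mathcal B(Z_j)\,|\,\cF_j)-H(\mathcal B(Z_j)\,|\,[Z]_s,\cF_j)\ge\theta-o(1).
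\]
Summing over $j$ gives $H([Z]_s\,|\,\cF^+)\ge l(\theta-o(1))$, contrary to the hypothesis.
\end{proof}

Let $\widehat\Omega$ be the probability space obtained by choosing a past according to $\mu$, and then a sequence of futures independently according to the conditional measure given that past. Denote by $x_0,x_1,\dots$ the values of $x$ on these futures. An $\cF^-$-measurable variable is also a variable on $\widehat\Omega$.

\begin{lemma}\label{lem:sample}
Let $Z$ be $\cF^-$-measurable, and let $W$ be a random variable which is both $\cF^-$- and $\cF^+$-measurable. Suppose that $\widehat\Omega$ is, up to a null set, a countable union of measurable pieces with the following property. For each piece there are $N$ and $C$ such that any two of its points with $W=W'$ satisfy
\[
|Z-Z'|\le C\max_{i\le N}d(x_i,x_i').
\]
Then $Z$ is $\cF^+$-measurable.
\end{lemma}
\begin{proof}
Subdivide the pieces so that (\ref{eq:holder}) applies to each of $x_0,\dots,x_N$. Given $\epsilon>0$, choose finitely many disjoint pieces of total probability at least $1-\epsilon$, and a common $N$ for them. Let $l=\lceil s/\kappa\rceil$, and let $\xi$ record the first $l$ letters of each of the first $N+1$ futures. On each chosen piece, $\xi$ and $W$ confine $Z$ to a set of diameter $O(e^{-s})$. Hence
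\[
H([Z]_s\,|\,\xi,W)\le O(1)+C\epsilon s,
\]
where $C$ depends only on the Grassmannian. The futures are independent given the past, so $H(\xi\,|\,\cF^-)=(N+1)lh$. Since $Z$ and $W$ are functions of the past,
\[
I([Z]_s;\xi\,|\,W)\le H(\xi\,|\,W)-H(\xi\,|\,\cF^-)\le(N+1)\big(H(\omega_0,\dots,\omega_{l-1})-lh\big)=o(s).
\]
Adding the two estimates and letting $\epsilon\to0$, we get $H([Z]_s\,|\,W)=o(s)$. Because $W$ is $\cF^+$-measurable, $H([Z]_s\,|\,\cF^+)\le H([Z]_s\,|\,W)$, and Lemma~\ref{lem:dimzero} applies.
\end{proof}

\subsection{The Zariski closures}
Let $\cP(\omega)\subset\mathcal X_\C$ be the Zariski closure of the support of the conditional law of $x$ given the past. Let $\cQ(\omega)\subset\mathcal Y_\C$ be the Zariski closure of the support of the conditional law of $y$ given the future. Both are defined over $\R$.

A subvariety of $\mathcal X_\C$ is determined by the linear spans of its images under the maps $\nu_D(x)=v_1^{\otimes D}\otimes v_2^{\otimes D}$, $D\ge1$. Measurability of varieties refers to these spans. In bounded degree the operations used below are constructible, so they preserve measurability.

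\begin{proposition}\label{prop:var}
\leavevmode
\begin{itemize}
\item[$(i)$] $\cP$ and $\cQ$ are equivariant, and each is both $\cF^-$- and $\cF^+$-measurable.
\item[$(ii)$] If $\mathcal O(\omega)\subset\cP(\omega)$ is a non-empty Zariski open subset which is equivariant and $\cF^-$-measurable, then $x(\omega)\in\mathcal O(\omega)$ almost surely. The same holds for $\cQ$, $\cF^+$ and $y$.
\item[$(iii)$] $\cP$ and $\cQ$ are irreducible.
\end{itemize}
\end{proposition}
\begin{proof}
By symmetry we treat only $\cP$. Let $Z_D(\omega)$ be the real span of the image under $\nu_D$ of the support of the conditional law of $x$. It is $\cF^-$-measurable. Conditioning further on the letter $\omega_0$, which almost surely has positive conditional probability, can only shrink the support. So $\omega_0Z_D(\sigma\omega)\subset Z_D(\omega)$. The two sides have the same expected dimension, so they are equal. Thus $Z_D$ is equivariant and its dimension is constant.

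Almost surely on $\widehat\Omega$, finitely many of the $\nu_D(x_i)$ form a basis of $Z_D$. Fix the indices of such a basis and a positive lower bound for its Gram determinant. On the resulting piece, $Z_D$ is a Lipschitz function of these $x_i$. Lemma~\ref{lem:sample}, with $W$ constant, shows that $Z_D$ is $\cF^+$-measurable. This proves $(i)$.

The event $x\in\mathcal O$ is invariant. If it had probability zero, the conditional law of $x$ would be carried by the proper closed subset $\cP\setminus\mathcal O$, which is impossible. This proves $(ii)$.

The number of irreducible components of $\cP$ is invariant, hence constant. By $(ii)$, $x$ lies on exactly one component $\cP_0(\omega)$, which is therefore defined over $\R$. The spans of $\cP_0$ are equivariant and take boundedly many values given the past. By Lemma~\ref{lem:dimzero} with time reversed, they are $\cF^-$-measurable. So $\cP_0$ carries the conditional law of $x$, and $\cP_0=\cP$.
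\end{proof}

\subsection{The splitting of the cross ratio}
We now show that Corollary~\ref{cor:mono} becomes an equality on $\cP\times\cQ$.

\begin{proposition}\label{prop:split}
For almost every $\omega$ the following holds, with $\bar x=x(\omega)$ and $\bar y=y(\omega)$. If $x\in\cP(\omega)$, $y\in\cQ(\omega)$, and the pairs $(x,y)$, $(x,\bar y)$, $(\bar x,y)$ are transverse, then
\[
\Phi(x,y)+\Phi(\bar x,\bar y)=\Phi(x,\bar y)+\Phi(\bar x,y).
\]
\end{proposition}
\begin{proof}
\emph{Step 1: an algebraic invariant of $y$.} The function $\Phi(\cdot,y)$ is transcendental but its differential is rational, and we encode the differential as a linear subspace. Let $T$ be the set of $(v,\dot v)\in\mathbf V_\C\times\mathbf V_\C$ such that $v$ represents a smooth point of $\cP$ and $\dot v$ is tangent at $v$ to the cone of homogeneous coordinates over $\cP$. It is irreducible. For $y$ with coordinates $w$, consider the quadratic forms
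\[
\alpha_w=\langle w_1,v_1\rangle\langle w_2,v_2\rangle,\qquad
\beta_w=a_1\langle w_1,\dot v_1\rangle\langle w_2,v_2\rangle+a_2\langle w_1,v_1\rangle\langle w_2,\dot v_2\rangle.
\]
Assume that $\alpha_w$ does not vanish identically on $T$. Then
\[
\eta_y=\frac{\beta_w}{\alpha_w}=\sum_ja_j\,d\log\langle w_j,v_j\rangle
\]
is a rational function on $T$. Let $U(y)$ be the space of pairs $(\alpha,\beta)$ of quadratic forms on $\mathbf V\times\mathbf V$ with $\alpha\beta_w=\beta\alpha_w$ on $T$. This space depends only on $\eta_y$. It also determines $\eta_y$, since it contains $(\alpha_w,\beta_w)$.

If $y$ is a smooth point of $\cQ$, let $\mathcal K_y\subset T_y\cQ$ consist of the vectors $\dot y$ for which the rational function
\[
R_{\dot y}(x)=\sum_ja_j\frac{\langle\dot w_j,v_j\rangle}{\langle w_j,v_j\rangle}
\]
is constant on $\cP$. This does not depend on the lift $\dot w$ of $\dot y$. After clearing denominators, both $U(y)$ and $\mathcal K_y$ are given by linear equations with coefficients polynomial in $w$. Let $\cQ^\circ$ be the set of smooth points of $\cQ$ at which $\alpha_w\not\equiv0$ on $T$ and both dimensions are minimal. It is Zariski open, and non-empty because $(\bar x,\bar y)$ is transverse. On its real points $U$ is an analytic map to a real Grassmannian. By Proposition~\ref{prop:var}, $\cQ^\circ$ is equivariant and $\cF^+$-measurable, so $y(\omega)\in\cQ^\circ$ almost surely. Put
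\[
Z(\omega)=U(y(\omega)),\qquad W(\omega)=(\cP(\omega),\cQ(\omega)).
\]
Then $Z$ is equivariant and $\cF^-$-measurable. We will verify the hypothesis of Lemma~\ref{lem:sample}.

\emph{Step 2: finitely many samples control $U$.} Consider a point of $\widehat\Omega$, and let $y$ be the value given by its past. Almost surely the $x_i$ are Zariski dense in $\cP$, and $(x_i,y)\in\cR$ for all $i$. For real $y'\in\cQ$ near $y$ set
\[
G(y')=\big(\Phi(x_i,y')-\Phi(x_0,y')\big)_{1\le i\le N}.
\]
The derivative of the $i$-th component in the direction $\dot y$ is $R_{\dot y}(x_i)-R_{\dot y}(x_0)$. By Zariski density we can choose $N$ so that $\ker dG=\mathcal K_y$ at $y$. At nearby points $y'$ we have $\mathcal K_{y'}\subset\ker dG$ and $\dim\mathcal K_{y'}=\dim\mathcal K_y$, while $\dim\ker dG$ cannot increase. So $\ker dG=\mathcal K_{y'}$ near $y$, and $G$ has constant rank there.

Along a path in a fibre of $G$, the derivative of $\eta_{y'}$ is the differential of $R_{\dot y'}$ on $\cP$, which is zero. Hence $U$ is locally constant on the fibres of $G$. By the constant rank theorem, $U$ factors smoothly through $G$ near $y$. Thus there is an integer $N'$ such that
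\begin{equation}\label{eq:UG}
|U(y')-U(y)|\le N'|G(y')-G(y)|\quad\text{for real }y'\in\cQ\text{ with }d(y,y')<1/N'.
\end{equation}

\emph{Step 3: the samples control $G$.} We cover $\widehat\Omega$ by countably many pieces as follows. On a piece, $N$ and $N'$ are fixed, $y$ lies in a closed ball $B$ of diameter less than $1/N'$, and $x_i$ lies in a closed ball $B_i$ for $i\le N$. The balls are taken from a countable family, and are so small that every pair in $B_i\times B$ is transverse. In particular $\Phi$ is Lipschitz on $B_i\times B$.

Take two points of one piece with the same $W$. Write their data as $(y,x_i)$ and $(y',x_i')$, and let $G$ be formed with the $x_i$. Corollary~\ref{cor:mono}, applied to $(x_i,y)$ and $(x_0',y')$, gives
\[
\Phi(x_i,y')-\Phi(x_i,y)\le \Phi(x_0',y')-\Phi(x_0',y)\le \Phi(x_0,y')-\Phi(x_0,y)+Cd(x_0,x_0').
\]
The same holds with $0$ and $i$ exchanged. So $|G(y')-G(y)|\le C\max_{i\le N}d(x_i,x_i')$. Together with (\ref{eq:UG}), this is the hypothesis of Lemma~\ref{lem:sample}. Therefore $Z$ is $\cF^+$-measurable.

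\emph{Step 4: conclusion.} The variables $Z$, $\cP$ and $\cQ$ do not change when the past is resampled given the future. So $\eta_y=\eta_{\bar y}$ for almost every $y$ with respect to the conditional law. The equation $\alpha_w\beta_{\bar w}=\alpha_{\bar w}\beta_w$ on $T$ is Zariski closed in $y$, so it holds on all of $\cQ$.

Let $y\in\cQ$ be transverse to $\bar x$. On the smooth points of $\cP$ transverse to $y$ and $\bar y$, the differential of $\Phi(\cdot,y)-\Phi(\cdot,\bar y)$ is the real part of $\eta_y-\eta_{\bar y}=0$. This set is connected and dense in $\cP$ in the classical topology, because $\cP$ is irreducible. Hence $\Phi(\cdot,y)-\Phi(\cdot,\bar y)$ is constant wherever it is defined on $\cP$.
\end{proof}

\section{The dimension of the stretch locus}\label{sec:dim}

We now read off the value of $L$ from Proposition~\ref{prop:split}, by letting the two points at infinity collide. We first check that they can collide inside $\cP\times\cQ$.

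\subsection{The diagonal}
Let $\pr$ denote the projections of $\mathcal X_\C$ and $\mathcal Y_\C$ to the complexified sphere.

\begin{lemma}\label{lem:arcs}
For almost every $\omega$ there are real analytic arcs $x(s)$ and $y(s)$, $|s|<\epsilon$, in the real points of $\cP(\omega)$ and $\cQ(\omega)$, such that:
\begin{itemize}
\item[$(i)$] $\pr x(s)=\pr y(s)=z(s)$, with $\dot z(0)\ne0$;
\item[$(ii)$] $(x(s),\bar y)$ and $(\bar x,y(s))$ are transverse, where $\bar x=x(\omega)$, $\bar y=y(\omega)$.
\end{itemize}
\end{lemma}
\begin{proof}
The point $z^+$ is not $\cF^-$-measurable. Indeed, $g_lo$ lies within bounded distance of the ray from $o$ to $z^+$, so $z^+$ leaves at most $Cl$ choices for $g_l$. The element $g_l$ determines the word $\omega_0\cdots\omega_{l-1}$, whose entropy given the past is $lh$. Hence there is $\delta>0$ such that, with positive probability, the support of the conditional law of $z^+$ has diameter larger than $2\delta$.

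Let $B(\omega)\subset\mathbb S$ be the closure of the image under $\pr$ of the smooth real points of $\cP(\omega)$. It is equivariant, and by Proposition~\ref{prop:var}$(ii)$ it contains the support just mentioned. By ergodicity there are, almost surely, infinitely many $l$ and points $\zeta_l\in B(\sigma^{-l}\omega)$ at distance at least $\delta$ from $z^+(\sigma^{-l}\omega)$. In the ball model, the distance from $g_{-l}^{-1}o$ to $z^+(\sigma^{-l}\omega)$ tends to zero, while $g_{-l}o\to z^-(\omega)$. It follows that $g_{-l}\zeta_l\to z^-(\omega)$. Since $g_{-l}\zeta_l\in B(\omega)$, we get
\begin{equation}\label{eq:back}
z^-(\omega)\in B(\omega).
\end{equation}

The variety $\pr\cP$ is $\cF^+$-measurable, so (\ref{eq:back}) shows that it carries the conditional law of $z^-$. Thus $\pr\cQ\subset\pr\cP$. By symmetry the two are equal to one irreducible variety $\cA$. It contains $z^+\ne z^-$, so $\dim\cA\ge1$.

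Call a point of $\cP$ or $\cQ$ \emph{regular} if it is smooth, its image is a smooth point of $\cA$, and $\pr$ is a submersion to $\cA$ there. The regular points form non-empty Zariski open sets. By Proposition~\ref{prop:var}$(ii)$, $\bar y$ is regular. Choose a neighborhood of $\bar y$ in the real points of $\cQ$ which consists of regular points transverse to $\bar x$. Its image is a neighborhood $O$ of $z^-$ in the real points of $\cA$.

A non-empty Zariski open subset of $\cP$ is dense in the smooth real points of $\cP$. So by (\ref{eq:back}) there is a regular real point of $\cP$, transverse to $\bar y$, whose image lies in $O$. Take an immersed analytic arc $z(s)$ in $O$ through this image, and lift it by the two submersions.
\end{proof}

\subsection{Integrality of the Lipschitz constant}\label{sec:int}

\begin{proof}[Proof of Theorem~\ref{thm:integer}]
Fix a typical $\omega$. Write $\bar x=(z^+,E)$ and $\bar y$ for its Oseledets data, and $\bar\Pi$, $\bar P$ for the corresponding projections. For $(x,y)\in\cP\times\cQ$ with $(x,\bar y)$ and $(\bar x,y)$ transverse, define
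\[
\Psi(x,y)=\Pi_{\bar x,y}\Pi_{x,\bar y}\big|_E,\qquad
\tau(x,y)=\frac{\Delta_1(x,y)\Delta_1(\bar x,\bar y)}{\Delta_1(\bar x,y)\Delta_1(x,\bar y)}.
\]
These are regular functions on a non-empty Zariski open set. By (\ref{eq:cross}) and Proposition~\ref{prop:split},
\begin{equation}\label{eq:det}
|\det\Psi|=|\tau|^{kL}.
\end{equation}
This holds first where $(x,y)$ is transverse, and then on the whole open set by continuity.

We claim that $\Psi$ is conformal. Let $\mathcal G$ be the set of $A\in GL(E)$ with $|\det A|=1$ and $(A\bar\Pi,\bar P)\in\cS$. It is a closed semigroup, it contains the identity, and it is bounded by (\ref{eq:semi}). So it is a compact group, and it preserves an inner product on $E$.

By Proposition~\ref{prop:proj}, the real points $x\in\cP$ with $(x,\bar y)\in\cR$ have full conditional measure, so they are Zariski dense in $\cP$. The same is true of the real points $y\in\cQ$ with $(\bar x,y)\in\cR$. For such $x$ and $y$,
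\[
(\Psi\bar\Pi,\ \tau\bar P)=(\Pi_{\bar x,y}\Pi_{x,\bar y},\ P_{\bar x,y}P_{x,\bar y})\in\cS.
\]
If $\tau\ne0$, then (\ref{eq:det}) gives $|\tau|^{-L}\Psi\in\mathcal G$. So $\Psi^T\Psi$ is a multiple of the identity on a Zariski dense subset of $\cP\times\cQ$, and hence everywhere. This proves the claim. At real points, (\ref{eq:det}) now gives
\begin{equation}\label{eq:norm}
\|\Psi\|=|\tau|^L.
\end{equation}

Restrict to the arcs of Lemma~\ref{lem:arcs}, and write $\Psi(s,t)=\Psi(x(s),y(t))$. For unit null vectors, $|(z(s),z(t))^\sharp|$ is comparable to the square of the distance from $z(s)$ to $z(t)$ in $\mathbb S$. Therefore, near the origin,
\[
c\,|s-t|^{2L}\le\|\Psi(s,t)\|\le C\,|s-t|^{2L}.
\]
Since $\Psi$ is real analytic, $\Psi=(s-t)^a\Psi_1$ for an integer $a\ge0$ and an analytic $\Psi_1$ which does not vanish identically on the diagonal. Comparing the two statements, $2L=a$ and $\Psi_1(0,0)\ne0$. Also $a\ge1$, because $L>0$.

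It remains to bound $a$. Choose a matrix entry $\psi$ of $\Psi$ for which the corresponding entry of $\Psi_1(0,0)$ is non-zero. By the definition of $\Psi$, we have $\psi(s,t)=\langle w(t),v(s)\rangle$ for analytic arcs $v$ in $V$ and $w$ in $V^*$. The numbers
\[
\partial_s^i\partial_t^j\psi(0,0)=\langle w^{(j)}(0),v^{(i)}(0)\rangle,\qquad0\le i,j\le a,
\]
vanish for $i+j<a$ and are non-zero for $i+j=a$. They form an invertible matrix of size $a+1$ which factors through $V$. Hence $a+1\le n$.
\end{proof}

\subsection{The dimension theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Theorem~\ref{thm:integer}, every $\cE_b$ grows subexponentially. Let $f:\HH\to\cN$ be continuous and equivariant. For $j\ge0$ let $\cI(f,j)\subset T^1M$ be the compact invariant set of vectors tangent to geodesics $c$ with
\[
d(f_{c(s)},f_{c(t)})\ge L|s-t|-j\quad\text{for all }s,t.
\]
Let $\mathcal D\subset\HH$ be a compact fundamental domain. Lift such a geodesic so that $c(0)\in\mathcal D$. Given $T>0$, choose $\gamma_\pm\in\Gamma$ with $c(\pm T)\in\gamma_\pm\mathcal D$. Then $\log\|\gamma_\pm\|=T+O(1)$, and
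\[
\log\max\big(\|\rho(\gamma_\pm)\|,\|\rho(\gamma_\pm)^{-1}\|\big)=d(f_{c(0)},f_{c(\pm T)})+O(1)\ge LT-O(1).
\]
So $\gamma_\pm\in\cE_b\cup\cE_b^{-1}$ for some $b$ independent of $T$ and of the geodesic. As $\gamma_\pm$ has word length $O(T)$, there are only $e^{o(T)}$ possible pairs $(\gamma_-,\gamma_+)$.

Two geodesics with the same pair stay a bounded distance apart on $[-T,T]$. After a bounded shift of the parameter, their tangent vectors at time $t$ are then $O(e^{|t|-T})$ apart. It follows that the flow on $\cI(f,j)$ has zero topological entropy. It also follows that $\cI(f,j)$ is covered by $e^{T+o(T)}$ balls of radius $e^{-T}$, so its upper box dimension is at most one.

For a best Lipschitz map $f$ we have $\cI\subset\cI(f,0)$. Since $\lambda=\pi(\cI)$ contains a geodesic, this proves $(i)$ and $(ii)$. The set in $(iii)$ is the countable union of the sets $\pi(\cI(f,j))$. It contains $\lambda$, because any two continuous equivariant maps are a bounded distance apart. This proves $(iii)$.
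\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:hitchin}]
Hitchin representations are irreducible (cf. \cite{labourie}). By \cite[Corollary 1.4]{PS}, the exponential growth rate in $T$ of the number of conjugacy classes with $\log r(\rho(\gamma))\le T$ is at most $2/(n-1)$, with equality only if $\rho$ is Fuchsian. Since $\log r(\rho(\gamma))\le L\ell(\gamma)$ and the length spectrum of $M$ has growth rate one, this rate is at least $1/L$.

Suppose $2L\le n-1$. Then equality holds, and $\rho$ is the Fuchsian representation of a hyperbolic structure in which no closed geodesic is longer than in $M$. By \cite[Theorem 3.1]{thurston}, that structure is $M$. In all other cases $2L>n-1$, and Theorem~\ref{thm:main} applies.
\end{proof}

\section{The crossing of leaves}\label{sec:cross}

This section is independent of Sections~\ref{sec:measure}--\ref{sec:dim}. We compare two estimates for the area spanned by the vectors which are stretched along two crossing leaves.

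\begin{proof}[Proof of Theorem~\ref{thm:cross}]
Let $f$ be a best Lipschitz map with $\cI_f=\cI$. Let $\cI^+$ be the set of vectors tangent to oriented geodesics $c$ for which there is $v\in V$ with
\[
f_{c(t)}(v)=e^{-Lt}\quad\text{for all }t\in\R.
\]
It is compact, invariant and contained in $\cI$. Every leaf has such an orientation: take vectors realizing $d(f_{c(-T)},f_{c(T)})=2LT$ and let $T\to\infty$. So $\pi(\cI^+)=\lambda$.

For $c$ and $v$ as above, choose $w_T\in V^*$ with $\langle w_T,v\rangle=1$ and $f^*_{c(-T)}(w_T)=e^{-LT}$. For $t\ge-T$, the Lipschitz condition gives $f^*_{c(t)}(w_T)\le e^{Lt}$, and pairing with $v$ gives the opposite inequality. In the limit we find $w$ with
\[
\langle w,v\rangle=1,\qquad f^*_{c(t)}(w)=e^{Lt}\quad\text{for all }t.
\]

Let $c_1,c_2$ be two such geodesics with $c_1(0)=c_2(0)=p$, making an angle $0<\theta\le1$. Let $v_i,w_i$ be the associated vectors. Evaluating the norms at $c_1(-T)$ gives
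\[
|\langle w_1,v_2\rangle|\le\lim_{T\to\infty}e^{L(d(c_1(-T),c_2(T))-2T)}=\cos(\theta/2)^{2L}.
\]
The same bound holds for $\langle w_2,v_1\rangle$. Therefore
\begin{equation}\label{eq:lower}
\langle w_1\wedge w_2,v_1\wedge v_2\rangle\ge1-\cos(\theta/2)^{4L}\ge c\,\theta^2.
\end{equation}

The representation $\Lambda^2\rho$ is reductive, so it has an equivariant $L_2$-Lipschitz map $\hat f$. (As noted in Section~\ref{sec:norms}, this does not require unboundedness.) By equivariance and compactness, $\hat f_q(v\wedge v')\le Cf_q(v)f_q(v')$ for all $q$, and similarly for the dual norms. Put $T=\log(1/\theta)$. The points $c_1(T)$ and $c_2(T)$ are a bounded distance apart, so
\[
\hat f_p(v_1\wedge v_2)\le e^{L_2T}\hat f_{c_1(T)}(v_1\wedge v_2)\le Ce^{(L_2-2L)T}=C\theta^{2L-L_2}.
\]
Using $c_1(-T)$ instead, we get the same bound for $\hat f^*_p(w_1\wedge w_2)$. Combined with (\ref{eq:lower}), this gives $\theta^2\le C\theta^{2(2L-L_2)}$. Since $2L-L_2>1$, the angle $\theta$ is bounded below.

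For $SL(2,\R)$ the representation $\Lambda^2\rho$ is trivial, so $L_2=0$. For $SL(3,\R)$ it is the dual of $\rho$, so $L_2=L$ by (\ref{eq:dual}).
\end{proof}

\end{document}
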